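# Finitely presented simple groups with prescribed dimension spectrum

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Throughout, dim denotes $\mathrm{cd}_R$ or $\mathrm{hd}_R$ for a nonzero commutative ring $R$. A group $G$ *realizes* $S\subseteq\mathbb N\cup\{\infty\}$ if $\{\dim H:H\le G\}=S$ for every such choice of dim.

**Previous results.** Fournier-Facio and Sun [FS] proved that every $S\supsetneq\{0,1\}$ that is finite or contains $\infty$ is realized by a finitely generated torsion-free simple group. This answered a question of Talelli and disproved a conjecture of Petrosyan. Their groups are never finitely presented, and they raise the problem of finitely presented examples.

For finitely presented simple groups, even the dimension of the whole group was a problem. Amir and Lazarovich [AL, Question 7.1] ask whether it can be anything other than $2$ or $\infty$. OpenAI [O1, O2] recently proved the Boone–Higman conjecture: every finitely generated group with solvable word problem embeds in a finitely presented simple group, even one of type $F_\infty$. These theorems do not control dimension or torsion. The simple groups of [O1] contain Thompson's group $V$.

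**New results.** We upgrade finite generation to finite presentation, and for finite sets to a finite classifying space.

**Theorem A.** *Let $\{0,1,2\}\subseteq S\subseteq\mathbb N\cup\{\infty\}$.*

1. *If $S$ is a finite subset of $\mathbb N$, then $S$ is realized by a simple group with a finite classifying space of dimension $\max S$.*
2. *If $3,\infty\in S$ and $S\cap\mathbb N$ is a $\Sigma^0_2$ set (for example, finite or recursively enumerable), then $S$ is realized by a finitely presented torsion-free simple group.*

Taking $S=\{0,1,2,n\}$ answers the question of Amir and Lazarovich in every dimension and gives arbitrarily large gaps. Taking $S=\{0,1,2,3,\infty\}$ gives a finitely presented counterexample to Petrosyan's conjecture. The main step is the following.

**Theorem B.** *Let $L$ be a finitely presented group with solvable word problem, and let $K$ be a $K(L,1)$. Then $L$ embeds in a finitely presented infinite simple group $G$ with a $K(G,1)$ obtained from $K$ by attaching finitely many $1$-cells and $2$-cells.*

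**Corollary C.** *Every finitely generated group $H$ with solvable word problem embeds in a finitely presented simple group $G$ with $\dim G\le\max\{3,\dim H\}$. If $H$ is torsion-free, so is $G$.*

**What is not claimed.** There are only countably many finitely presented groups, so some restriction on infinite $S$ is necessary. I do not know whether the hypotheses $2\in S$ and $3\in S$ can be removed. Unlike in [FS], the top dimension is also attained by proper subgroups. Theorem A also holds for geometric dimension, except that a subgroup with $\mathrm{cd}_{\mathbb Z}=2$ might have geometric dimension $3$.

**Method and credit.** We embed a recursively presented group $M=\langle a,b\rangle$ in a finitely presented group, and then equate every generator of the larger group with a long word in $a,b$. A cutting lemma shows that the result does not collapse. Kleene's recursion theorem lets us choose the relators of $M$ so that the result is simple.

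Section 2 adapts Aanderaa and Cohen [AC]. Section 3 gives a relative form of the embedding theorems of Clapham [C] and Sapir [Sa]. The relators of Section 4 are inspired by Muranov [M]. Self-reference is used for monoids in [O1]. No result of these papers is assumed. Section 7 uses one theorem of [FS].

**Conventions.** $W_e$ is the $e$-th recursively enumerable (r.e.) subset of $\mathbb N$. We use the following standard facts.

- **(G1)** A graph of aspherical spaces with $\pi_1$-injective edge maps is aspherical.
- **(G2)** In an amalgam or HNN extension, choose subgroups of the vertex groups whose intersections with each edge group agree from both sides. Together with the stable letters they generate the induced amalgam or HNN extension, which meets each vertex group in the chosen subgroup.
- **(G3)** If $H$ acts on a tree without inversions, then $\dim H\le\sup\{\dim H_v,\ 1+\dim H_\varepsilon\}$, over all vertices $v$ and edges $\varepsilon$.
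- **(G4)** Reduced forms in a graph of groups are computable if the word problems of the vertex groups and membership in the edge groups are decidable.

## 2. Machine groups

Fix $h\ge2$, a word $z$ over a finite alphabet $C^{\pm1}$, integers $d_t\ge1$ and signs $\eta_t$. Let $I$ be an r.e. set of numbers of the form $2^x3^y5^n$. Put
$$Q=\Big\langle C,a_1,b_1,\dots,a_h,b_h\ \Big|\ z\prod_{t=1}^h a_t^{d_tk}b_t^{\eta_t}a_t^{-d_tk}\quad(k\in I)\Big\rangle .$$

**Lemma 2.1.** *From an index for $I$ one can compute a finite aspherical presentation of a group $P$ and an embedding $Q\le P$. The word problem of $P$ and membership in $Q$ are decidable with oracle $I$, uniformly in the index.*

*Proof.* **The machine.** Take a register machine that halts on $(x,y,n)$ exactly when $2^x3^y5^n\in I$. We build a second machine. In its start state $s_0$ it checks that all registers other than the three input registers are empty, and rejects otherwise. It then runs in rounds.

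A round clears all auxiliary registers except a time bound, increases the bound, and copies the input and the bound. It then simulates the first machine on the copied input, counting down the copied bound. If the simulation halts, all registers are cleared and the machine stops in a state $s_\infty$. If time runs out, a new round begins.

From any state and any register contents, this machine eventually stops or begins a round. From the beginning of a round, it reaches $s_\infty$ exactly when the input registers code an element of $I$.

Encode the registers as the exponents of the first few primes in an integer. A *configuration* is a pair $(s,n)$ with $s$ a state and $n\in\mathbb Z$. The increments and conditional decrements become finitely many *rules* with disjoint domains,
$$\theta:(s,i+pk)\mapsto(s',j+qk)\qquad(k\in\mathbb Z),$$
where $p,q\ge1$. Let $\mathcal A$ be the set of configurations leading to the terminal configuration $\kappa_0=(s_\infty,1)$. No $(s,0)$ lies in $\mathcal A$. By the preceding paragraph, $\mathcal A$ is decidable with oracle $I$, and $(s_0,k)\in\mathcal A$ if and only if $k\in I$.

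**An HNN extension.** After inverting some $b_t$, the relations of $Q$ read
$$z\prod_{t<h}a_t^{d_tk}b_ta_t^{-d_tk}=a_h^{d_hk}b_ha_h^{-d_hk}.$$
Let $F$ be free on $C$ and the $a_t,b_t$ with $t<h$, and let $F'$ be free on $a_h,b_h$. Let $\Phi\ge F$ be free on $C$ and letters $a_t,b_{t,s}$, for $t<h$ and all states $s$, where $b_{t,s_0}=b_t$. Put
$$c_{(s,n)}=z\prod_{t<h}a_t^{d_tn}b_{t,s}a_t^{-d_tn},\qquad D=\langle c_\kappa:\kappa\in\mathcal A\rangle .$$
For $\Omega=(s,i+p\mathbb Z)$, let $A_\Omega\le\Phi$ have the free basis consisting of $C$, the $a_t^{d_tp}$ and the $a_t^{d_ti}b_{t,s}a_t^{-d_ti}$. A rule $\theta:\Omega\to\Omega'$ gives an isomorphism $A_\Omega\to A_{\Omega'}$ matching these bases. It sends $c_\kappa$ to $c_{\theta\kappa}$. Let $H$ be the HNN extension of $\Phi$ with one stable letter $\theta$ for each rule.

Let $\pi$ retract $\Phi$ onto $\langle a_1,b_{1,s}\rangle=N\rtimes\langle a_1\rangle$, where $N$ is free on the $a_1^nb_{1,s}a_1^{-n}$. The $\pi(c_\kappa)$ are distinct basis elements of $N$. So the $c_\kappa$ are free, and membership in $D$ is decidable with the oracle.

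Let $A=A_\Omega$, or let $A=F$ and $\Omega=(s_0,\mathbb Z)$. Then $c_\kappa\in A$ for $\kappa\in\Omega$. Also $\pi(A)\subseteq N_A\langle a_1\rangle$, where $N_A$ is generated by a subset of the basis that contains $\pi(c_\kappa)$ exactly when $\kappa\in\Omega$. Hence
$$D\cap A=\langle c_\kappa:\kappa\in\mathcal A\cap\Omega\rangle.\tag{1}$$
Membership in $DA$ is also decidable. Indeed, if $f=da$, we may assume that $d$ does not end in $c_\kappa^{\pm1}$ with $\kappa\in\Omega$. Then $\pi(d)$ is a prefix of the $N$-component of $\pi(f)$, which leaves finitely many candidates for $d$.

For $\kappa$ in the domain of $\theta$, we have $\kappa\in\mathcal A$ if and only if $\theta\kappa\in\mathcal A$. So by (1) and (G2), the subgroup $\Lambda$ generated by $D$ and the stable letters satisfies $\Lambda\cap\Phi=D$. Its defining relations are $\theta^{-1}c_\kappa\theta=c_{\theta\kappa}$, one for each $\kappa\in\mathcal A\setminus\{\kappa_0\}$. Each relation expresses $c_\kappa$ through a configuration closer to $\kappa_0$. Hence $\Lambda$ is free on $c_{\kappa_0}$ and the stable letters.

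Membership in $\Lambda$ and in $\Lambda F$ is decidable by induction on the number of stable letters. A reduced word $f\theta^{\pm1}\cdots$ can lie in either set only if $f=da\in DA$, where $A$ is the associated subgroup that passes through $\theta^{\pm1}$. In that case we multiply on the left by $(d\theta^{\pm1})^{-1}$ and continue. For elements of $\Phi$ we test membership in $D$ or $DF$.

**The group $P$.** Construct $H'\ge F'$, $c'_\kappa$ and $\Lambda'$ in the same way from the right-hand sides of the relations. Let $P=H*_{\Lambda=\Lambda'}H'$, matching the finite free bases. By (G1), its natural finite presentation is aspherical. We have $c_\kappa=c'_\kappa$ for $\kappa\in\mathcal A$, so (1) and (G2) give $\langle F,F'\rangle\cong Q$.

The word problem is decidable by (G4). A reduced product of at least two syllables lies in $Q$ only if its last syllable lies in $\Lambda F$ or $\Lambda'F'$. In that case we remove the factor in $F$ or $F'$ and use induction. A single syllable lies in $Q$ exactly when it lies in $F$ or $F'$. ∎

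## 3. A Higman embedding by subdivision

Fix a CW complex $B$ with one vertex $v_0$ and finite $2$-skeleton. Fix a computable sequence $(r_n)$ of nonempty cyclically reduced words in its edges. For $J=W_e$, let $Y$ be $B$ with a disc $\Delta_n$ attached along $r_n$ for each $n\in J$. Put $M=\pi_1Y$.

Subdivide each edge of $B$ into eight edges, obtaining a graph $\Gamma$. Subdivide $\Delta_n$ as the square grid $[0,2|r_n|]^2$. Edges of the discs not in $\Gamma$ are *grid edges*, oriented by increasing coordinate. We colour the cells as follows.

- Each vertex and edge of $\Gamma$ has its own colour.
- An interior vertex $(x,y)$ of a disc has colour $(x,y)\bmod2$.
- A grid edge is coloured by its direction and the ordered pair of colours of its endpoints.
- A square is coloured by the ordered quadruple of colours of its vertices, starting from the lower left.

Below, $\varepsilon$ and $\alpha$ range over the finitely many colours of grid edges and of squares that occur when $J=\mathbb N$. Each $\alpha$ determines four distinct edge colours.

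Let $V$ be the vertex set of $Y$. Let $Y_\varepsilon$ consist of $V$ and the edges of colour $\varepsilon$. Let $Y_\alpha$ consist of $V$, all edges with one of the four edge colours of $\alpha$, and the squares of colour $\alpha$.

**Lemma 3.1.**

1. *The components of $Y_\varepsilon$ and $Y_\alpha$ are contractible. Any two vertices of a component are joined in it by a path of at most $8$ edges.*
2. *An edge loop at $v_0$ with $k$ edges is homotopic in $Y$ to a word of length at most $k/4$. The same holds for arbitrary closed edge paths up to free homotopy.*

*Proof.* (1) The components of $Y_\varepsilon$ are stars. Let $\square$ be a model square of colour $\alpha$, and let $\beta$ be its part in $\Gamma$. Thus $\beta$ is empty, one edge, or two consecutive edges.

Each grid edge of $Y_\alpha$ determines the unique square $\sigma$ of its disc in which it has the same position as in $\square$. The same holds for interior vertices with a colour of $\alpha$, and an edge and its interior endpoints determine the same $\sigma$. So, apart from isolated vertices, $Y_\alpha$ is a union of subcomplexes of copies of $\square$, one for each $\sigma$, glued along $\beta$.

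If one of these subcomplexes contains $\partial\square$, then $\sigma$ has colour $\alpha$, so the square is present too. (When $\beta$ has two edges, its middle vertex is determined by its ends, since $\Gamma$ has girth $8$.) This proves (1).

(2) Two boundary points of a square grid that are joined by $k$ edges are joined along the boundary by at most $2k$ edges. Push the path into $\Gamma$ and reduce it. Each letter uses eight edges. ∎

Put $Z_0=Y$. We build three graphs of spaces, with $Z_{i-1}$ a vertex space of $Z_i$, and write $M_i=\pi_1(Z_i,v_0)$.

**Level 1.** Put
$$Z_1=Y\cup\mathrm{Cone}(V),\quad Z_{1,\varepsilon}=Y_\varepsilon\cup\mathrm{Cone}(V),\quad Z_{1,\alpha}=Y_\alpha\cup\mathrm{Cone}(V).$$
The vertex spaces are $Y$ and the cone point, and the edge spaces are points. So $M_1$ is the free product of $M$ and a free group. By Lemma 3.1, $Z_{1,\varepsilon}$ and $Z_{1,\alpha}$ are homotopy equivalent to graphs. They are $\pi_1$-injective, since their reduced paths remain reduced in $Z_1$. Collapsing the cone turns each edge of $Y$ into a loop. The group $E_\varepsilon=\pi_1Z_{1,\varepsilon}$ is free on the edges of colour $\varepsilon$.

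**Level 2.** A grid edge starting at $(x,y)\in\Delta_n$, or a square with that lower left vertex, has *code* $2^x3^y5^n$. Embed $E_\varepsilon$ in $F_\varepsilon=F(a_\varepsilon,b_\varepsilon)$ by sending the edge of code $k$ to $a_\varepsilon^kb_\varepsilon a_\varepsilon^{-k}$. Form $Z_2$ by attaching to $Z_1$ a rose for each $F_\varepsilon$, using a cylinder over $Z_{1,\varepsilon}$.

Let $Z_{2,\alpha}$ consist of $Z_{1,\alpha}$ and the cylinders and roses for the grid edge colours of $\alpha$. It is aspherical, and $Q_\alpha=\pi_1Z_{2,\alpha}$ embeds in $M_2$ by (G2). The bottom, right, top and left edges of a square of code $k$ have codes $k,2k,3k,k$ whenever they are grid edges. So $Q_\alpha$ has the form treated in Section 2. Here $C$ is the set of $\Gamma$-edges of $\alpha$, and $I$ is the set of codes of squares of colour $\alpha$.

**Level 3.** Let $P_\alpha\ge Q_\alpha$ be given by Lemma 2.1. Form $Z_3$ by attaching to $Z_2$ the presentation complex of each $P_\alpha$, using a cylinder over $Z_{2,\alpha}$.

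**Proposition 3.2.**

1. *$M$ embeds in $M_3$. Relative to $B$, the space $Z_3$ is homotopy equivalent to $B$ with finitely many $1$-cells and $2$-cells attached. A finite presentation of $M_3$ is computable from $e$.*
2. *If $Y$ is aspherical, so are all $Z_i$.*
3. *With oracles for $J$ and the word problem of $M$, reduced forms at all three levels are computable, uniformly in $e$.*
4. *For $H\le M_3$ we have $\dim H\le\max\{3,\sup_g\dim(H\cap M^g)\}$. If $M$ is torsion-free, so is $M_3$.*

*Proof.* (1) Vertex groups embed. Collapse the cone and the cylinders of level 2. Then $Z_2$ becomes a complex $\bar B$ with the squares attached, where $\bar B$ is homotopy equivalent to the wedge of $B$ and a finite rose. The subspace $Z_{2,\alpha}$ becomes a finite rose $R_\alpha$ with the squares of colour $\alpha$ attached.

After attaching the cylinders of level 3, each square $\sigma$ is a free face of $\sigma\times[0,1]$. Collapse all these $3$-cells. What remains is $\bar B$, the finite complexes $R_\alpha\times[0,1]$, and the presentation complexes of the $P_\alpha$.

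(2) This is (G1).

(3) Reduced paths in $Z_1$ are computable from the word problem of $M$. A reduced loop represents an element of $\pi_1Z_{1,\alpha}$ exactly when each maximal subpath in $Y$ is homotopic to a path in $Y_\alpha$. This is decidable by the description of the components in Lemma 3.1. The same argument applies to $E_\varepsilon$. Membership in $E_\varepsilon\le F_\varepsilon$ is decidable from $J$. So (G4) applies at level 2.

An element of $M_2$ lies in $Q_\alpha$ exactly when its reduced form uses only the $F_\varepsilon$ belonging to $\alpha$ and all its $M_1$-syllables lie in $\pi_1Z_{1,\alpha}$. Together with Lemma 2.1, this lets us apply (G4) at level 3.

(4) Apply (G3) at each level, using $\dim Q_\alpha\le\dim P_\alpha\le2$. For the last assertion, finite subgroups fix vertices. ∎

## 4. The relators and a counting lemma

From now until Section 7, $B$ is the rose on $a,b$. Let $(g_n,x_n)_{n\ge0}$ be a computable list of all pairs in which $g$ is a reduced word beginning and ending with $a^{\pm1}$ and $x\in\{a,b\}$. Each pair is listed infinitely often. Every nontrivial element of $F(a,b)$ is conjugate to some $g_n$.

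A *block of size $\ell$* is a word $ba^{k_1}ba^{k_2}\cdots ba^{k_\ell}b$ with all $k_i>0$. Choose computably:

- blocks $w_1,w_2,\dots$ of size $10^5$;
- for each $n$, blocks $u_{n,1},\dots,u_{n,10}$ of size $\ell_n=20|g_n|+n+76$.

We require that no exponent is used twice in the whole collection. Put
$$r_n=\prod_{i=1}^5u_{n,2i-1}\,g_n\,u_{n,2i},\qquad r_n'=x_nu_{n,1}u_{n,2}\cdots u_{n,10}.$$
These words are cyclically reduced, and
$$r_n=r_n'=g_n=1\quad\Longrightarrow\quad x_n=1.\tag{2}$$
For $J\subseteq\mathbb N$, let $Y$ be the presentation complex of $M=\langle a,b\mid r_n,r'_n\ (n\in J)\rangle$. Give $r_n$ and $r_n'$ the *weight* $n+20$.

**Pictures.** Let $U$ be a compact subsurface of the oriented sphere with $p\ge1$ boundary circles. Let $f:U\to Y$ read a cyclic word in $a,b$ on each circle. Suppose these words are divided into $m$ subwords $w_j^{\pm1}$, called *$w$-sides*, and other subwords, called *gaps*.

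After a homotopy relative to $\partial U$, finitely many disjoint interior discs, called *cells*, map onto $2$-cells of $Y$. The rest of $U$ maps to $B$, transversely to the midpoint of $b$. The preimage of that midpoint consists of arcs and circles. We call this a *picture*.

Let $\mathcal G$ be the graph whose vertices are the cells and boundary circles and whose edges are these arcs. It is drawn on the spheres obtained by capping the components of $U$. Each edge joins a letter $b$ to a letter $b^{-1}$. Each corner is labelled by a power of $a$. A corner is *good* if it lies inside a $w$-side or inside a displayed block $u_{n,i}$ of a cell, and *bad* otherwise.

The picture is *reduced* if no edge joins corresponding letters of two cells with the same relator, or of two $w$-sides with the same $w_j$. Two cells joined in this way can be removed by a homotopy.

A *twin edge* joins corresponding letters of the same block $u_{n,i}$ in an $r_n$-cell and an $r'_n$-cell. Let $\Theta$ be the bipartite graph of cells and twin edges, drawn in the original sphere. If both $u_{n,2i-1}$ and $u_{n,2i}$ on a cell carry twin edges, call the corner of $\Theta$ between the last edge on the former and the first edge on the latter *critical*. A *critical bigon* is a two-sided face of a component of $\Theta$ that has a critical corner.

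The two cells of a critical bigon have opposite orientations. So, up to inversion, its boundary reads $u'g_nu''$ along one cell and $(u'u'')^{-1}$ along the other. Thus
$$\text{the boundary of a critical bigon is freely conjugate to }g_n^{\pm1}.\tag{3}$$

**Lemma 4.1.** *Consider a reduced picture in which every component of $\Theta$ has at most two critical bigons. Let $\mathcal G'$ be a union of components of $\mathcal G$ that contains all $w$-sides and all components without a boundary circle. Let $\omega$ be the total weight of its cells and $t$ the total length of its gaps. Then*
$$10^5m+\omega\le16p+4m+4t.$$

*Proof.* Call a block on a cell *free* if it carries no twin edge. We first show that a component of $\Theta$ with $k$ cells has at least $k$ free blocks. This is clear for $k=1$. Otherwise all faces have even degree, and Euler's formula gives $\sum(\deg-2)=2k-4$. So the faces of degree at least $4$ have at most $4k-8$ corners. There are therefore at most $4k$ critical corners. Of the $5k$ pairs of blocks, at least $k$ must contain a free block.

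All cells in a component of $\Theta$ have the same index $n$. Hence the $w$-sides and free blocks of $\mathcal G'$ contain at least $10^5m+\sum\ell_n$ good corners, where the sum is over the cells of $\mathcal G'$.

We now bound this number from above. Let $\mathcal G'$ have $q$ cells and $N$ bad corners. Counting letters $b^{\pm1}$ gives
$$N\le m+t+\sum(10+5|g_n|).$$

Consider the faces of each component of $\mathcal G$ separately. Call a face *occupied* if it contains another component. There are at most $p+q$ components. On each sphere, the components and the complementary regions form a tree under incidence. So the number $O$ of occupied faces is at most $2(p+q)$.

An unoccupied face maps to $B$, so the product of its corner labels is trivial. In particular, an unoccupied monogon has a bad corner, and $\mathcal G'$ has at most $O+N$ monogons. By Euler's formula, its faces of degree at least $3$ have at most $3(2(p+q)+O+N)$ corners. Occupied faces of degree at most $2$ have at most $2O$ corners. Bigons with a bad corner have at most $N$ good corners.

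There remain the unoccupied bigons with two good corners. Their labels are inverse, so the two corners have the same position in the same block. Since the picture is reduced, both edges are twin edges. These corners lie neither in $w$-sides nor in free blocks. Therefore
$$10^5m+\sum\ell_n\le16(p+q)+4N\le16p+4m+4t+\sum(56+20|g_n|).$$
This is the claimed inequality. ∎

Call $J$ *admissible* if $g_n\ne1$ in $M$ for all $n\in J$. Let $\mathsf M^J(v)$ be the oracle algorithm that accepts a word $v$ if it has a van Kampen diagram of total weight at most $16+4|v|$, and rejects otherwise. It always halts.

**Lemma 4.2.** *If $J$ is admissible, then $\mathsf M^J$ solves the word problem of $M$, and $Y$ is aspherical. If $J$ is not admissible, then $\mathsf M^J$ accepts $g_n$ for some $n\in J$.*

*Proof.* Let $J$ be admissible, and take a reduced picture on a disc with boundary $v$. By (3), every critical bigon contains the boundary circle. So each component of $\Theta$ has at most one, and Lemma 4.1 gives $\omega\le16+4|v|$. For the empty word this forces the picture to have no cells. Hence $\pi_2Y=0$.

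If $J$ is not admissible, take a disc picture with the fewest cells among all pictures for all $g_n$ with $n\in J$. It is reduced. A critical bigon not containing the boundary would give a smaller such picture. So the same estimate applies. ∎

## 5. Cutting diagrams

Fix $L$ and $K$ as in Theorem B. Replacing $L$ by $L*\mathbb Z$, assume $L$ is infinite. For $J=W_e$, apply Section 3 to the relators $r_n,r_n'$ $(n\in J)$, numbered $2n$ and $2n+1$.

Join $K$ to $Z_3$ by an edge at $v_0$, treating it as one more vertex space at level 3. Call the result $Z$, and put $G_0=\pi_1Z=M_3*L$. Every edge colour occurs in some square colour. So $G_0$ is generated by the generators $\gamma_1,\dots,\gamma_k$ of the $P_\alpha$ and of $L$. Define
$$G=G_0/\langle\!\langle\rho_1,\dots,\rho_k\rangle\!\rangle,\qquad \rho_j=\gamma_j^{-1}w_j .$$
The group $G$ is finitely presented. It is generated by $a,b$, and it satisfies $r_n=r'_n=1$ for $n\in J$.

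For the rest of this section, assume $J$ is admissible. Then $Z$ and all $Z_i$ are aspherical. Reduced forms are computable with oracle $J$, uniformly in $e$.

A *diagram* is a map $f:\Sigma\to Z$ from a disc with $m$ holes, where each hole reads some $\rho_j^{\pm1}$. The outer circle has a base point $o$. For $v\in G_0$, let $\mathrm{Area}(v)$ be the least number of holes in a diagram whose outer circle represents $v$. It is finite exactly when $v=1$ in $G$.

A diagram is *reduced* if no simple arc with null-homotopic image joins corresponding points of two holes with inverse labels. Such a pair of holes can be cancelled, so diagrams of minimal area are reduced.

**Short subspaces.** The *short subspaces* are:

- in $Z$, the union of $Z_{2,\alpha}$ with its cylinder and the complex of $P_\alpha$, and also the union of $K$ with its edge;
- in $Z_2$, $Z_1$ and $Z_0$, the subspaces $Z_{2,\alpha}$, $Z_{1,\alpha}$ and $Y_\alpha$ respectively.

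A short subspace contains every cylinder whose interior it meets. So a path in it is homotopic to a reduced path in it, and likewise for closed paths and cyclic reduction. At each level, the edge spaces lie in short subspaces of the level below. So do the intersections of short subspaces with the level below.

**Standard loops.** Given a word $v$ in the generators of $G_0$, compute a reduced form at level 3. Then compute reduced forms of its $M_2$-syllables at level 2, and of their $M_1$-syllables at level 1. The maximal subpaths in $Y$ of the resulting loop are edge paths, possibly constant, which we call *pieces*.

By inserting a spur, make each piece pass through $v_0$ at a *marked point*. The result is the *standard loop* of $v$. Let $\|v\|$ be the total number of edges in its pieces. Let $\mathrm{Pos}(v)\subset G_0$ be the finite set represented by its initial segments ending at marked points. Both are computable with oracle $J$.

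**Lemma 5.1 (cutting).** *Let $f:\Sigma\to Z$ be a diagram with $m\ge1$ holes whose outer circle reads the standard loop of $v$. After a homotopy fixing $o$, the marked points and the $w$-sides of the holes, there is a compact subsurface $U\subseteq\Sigma$ with $f(U)\subseteq Y$ such that:*

1. *$\partial U$ has at most $3000m$ circles, and consists of all $m$ $w$-sides together with gaps;*
2. *the gaps have total length at most $6000m+\|v\|$;*
3. *the gaps on circles without marked points have total length at most $6000m$.*

*If instead the outer circle maps into a short subspace, the same holds with no marked points and with $\|v\|$ replaced by $0$.*

*Proof.* We descend through the three levels. At each level we have a surface with planar components whose boundary is divided into $s$ *sides*, each an arc or a whole circle. A side is a $w$-side, a part of the standard loop, or a *short side*, meaning one that maps into a short subspace. Initially each hole has a $w$-side and a short side, so $s\le2m+1\le3m$.

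Homotope the short sides to be reduced, or cyclically reduced if they are circles. The other sides are already reduced. At levels 3 and 2, arrange that cylinders are crossed along $\{v_0\}\times[0,1]$.

Make the map transverse to the middle slices of the cylinders. Their preimage consists of arcs and circles. Circles bounding discs can be removed, because edge spaces are $\pi_1$-injective and the target is aspherical. Cut along the remaining arcs and circles to obtain *regions*.

The *break points* of a region are the endpoints of sides and of cutting arcs on its boundary. If a region $R$ has $c$ break points, put $\mathrm{ind}(R)=\chi(R)-c/4$. Cutting preserves the total index, so the sum of all indices is at least $-5s/4$.

A region of positive index is a disc with at most three break points. It is not bounded by a cutting circle. Since sides are reduced, it is not a bigon between a cutting arc and a segment of one side. So it contains an original break point or a whole circular side. There are at most $s$ such regions, each of index at most $1$. Hence any collection of regions has total index at least $-9s/4$.

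A planar region with $d$ boundary circles and $c$ break points has at most $d+c\le5-4\,\mathrm{ind}(R)$ sides. Keep only the regions containing $w$-sides. There are at most $m$ of them, so together they have at most $9s+5m$ sides.

Retract half-cylinders so that these regions map into the level below. The cutting arcs, the cutting circles and the segments of short sides all become short sides. These homotopies extend over $\Sigma$.

After the three steps, the bound on the number of sides has become $32m$, then $293m$, then $2642m$. We obtain a subsurface $U$ mapping to $Y$ whose sides are $w$-sides, pieces, and paths in the $Y_\alpha$.

By Lemma 3.1(1), each short side can be replaced by a path of at most $8$ edges. Apply Lemma 3.1(2) to each maximal run of sides other than $w$-sides, keeping $o$ and the marked points fixed. This produces the gaps. Each short side contributes at most two letters, and the pieces contribute at most $\|v\|$ in total. ∎

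Put $\mu=\inf_{n\in J}\mathrm{Area}(g_n)\in\mathbb N\cup\{\infty\}$.

**Proposition 5.2.** *Consider a reduced diagram with $m$ holes, where $1\le m\le\mu$.*

1. *Its outer circle does not map into a short subspace.*
2. *If the outer circle represents a word $v$, then $m\le4\|v\|$. Moreover, $\mathrm{Area}(cv)\le m-1$ for some $c$ in a finite set $\mathcal C(v)$ of conjugates of the $\rho_j^{\pm1}$. The set $\mathcal C(v)$ is computable from $e$ and $v$ with oracle $J$.*

*Proof.* Suppose the outer circle is short or reads the standard loop of $v$. Take $U$ from Lemma 5.1, and a picture on $U$ with the fewest cells. It is reduced, since an edge joining corresponding letters of two $w$-sides would let us cancel two holes.

View $U$ in the sphere obtained by capping $\Sigma$. By (3), a critical bigon that does not contain the outer circle gives a diagram for some $g_n^{\pm1}$ with $n\in J$. Since $m\le\mu$, it contains all $m$ holes. The faces of a component of $\Theta$ are disjoint, so each component has at most two critical bigons. Lemma 4.1 with $\mathcal G'=\mathcal G$ gives
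$$10^5m+\omega\le72004m+4\|v\|.$$
In the short case this is impossible, which proves (1). In the other case it gives $m+\omega\le4\|v\|$.

Suppose no component of $\mathcal G$ contains both a $w$-side and a marked point. Apply Lemma 4.1 to the union of the components without marked points. By Lemma 5.1(3) we get $10^5m\le72004m$, a contradiction.

So a simple arc joins a marked point to the base point of some hole, running along edges of $\mathcal G$ and alongside cells and boundary circles, each used at most once. Its image is homotopic to a word $y$ in $a,b$ that is no longer than the total perimeter of all cells and circles. This perimeter has a computable bound, by $m+\omega\le4\|v\|$ and Lemma 5.1(2).

Cutting $\Sigma$ along the arc gives a diagram with $m-1$ holes for $cv$, where $c=hy\rho_j^{\pm1}(hy)^{-1}$ and $h\in\mathrm{Pos}(v)$. Let $\mathcal C(v)$ consist of all such elements with $|y|$ within the bound. ∎

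## 6. Proof of Theorem B

Define an oracle algorithm $\mathsf G^J(e,v)$ as follows. It computes $\|v\|$. It then lists all words obtained from $v$ by at most $4\|v\|$ steps $v'\mapsto cv'$ with $c\in\mathcal C(v')$. It accepts if one of them is trivial in $G_0$, and rejects otherwise.

If $J=W_e$ is admissible, this algorithm halts, and it accepts only words that are trivial in $G$. By Proposition 5.2(2) and induction on area,
$$\mathsf G^J(e,v)\text{ accepts whenever }\mathrm{Area}(v)\text{ is finite and at most }\mu.\tag{4}$$

**Choosing $J$.** Given $e$, enumerate a set in stages $i=0,1,2,\dots$. Let $J_i$ be the finite set enumerated before stage $i$. At stage $i$, run $\mathsf M^{J_i}(g_i)$ and $\mathsf G^{J_i}(e,g_i)$. If both reject, enumerate an $n$ with $(g_n,x_n)=(g_i,x_i)$ that exceeds every oracle query made so far. If a computation diverges, nothing more is enumerated.

By Kleene's recursion theorem, there is an $e$ for which the enumerated set is $J=W_e$. Fix this $e$.

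By the choice of the enumerated numbers, every completed computation has the same outcome with oracle $J$. Hence $\mathsf M^J$ rejects $g_n$ for every $n\in J$. By Lemma 4.2, $J$ is admissible.

If stage $i$ never ended, we would have $J=J_i$, and $\mathsf G^J(e,g_i)$ would diverge. This is impossible for admissible $J=W_e$. So every stage ends.

If $\mu$ were finite, it would be attained by some $g_n$ with $n\in J$. By (4), $\mathsf G^J(e,g_n)$ would accept, whereas it rejects. Therefore $\mu=\infty$, and Proposition 5.2 applies to every reduced diagram with at least one hole.

**Embedding.** If a nontrivial element of $L$ were trivial in $G$, a minimal diagram for it would contradict Proposition 5.2(1). So $L\le G$, and $G$ is infinite.

**Simplicity.** Every nontrivial element of $G$ is conjugate to a listed word $g$. Both algorithms reject $g$. So for each $x\in\{a,b\}$, some $n\in J$ has $(g_n,x_n)=(g,x)$. By (2), the normal closure of $g$ contains $a$ and $b$, and hence equals $G$.

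**Asphericity.** Let $X$ be $Z$ with $2$-cells attached along $\rho_1,\dots,\rho_k$. Choose a map $S^2\to X$ with the fewest discs mapping to the new cells in its free homotopy class. If there are any such discs, remove them, together with one small disc mapped to $v_0$. This gives a reduced diagram with constant outer circle, contradicting Proposition 5.2(1). So the map lands in the aspherical space $Z$, and $\pi_2X=0$.

By Proposition 3.2(1), we may replace $X$ by a complex obtained from $K$ by attaching finitely many $1$-cells and $2$-cells. Since $L$ embeds, the preimage of $K$ in $\widetilde X$ has contractible components. Hence $H_i(\widetilde X)=0$ for $i\ge3$. Also $H_2(\widetilde X)=\pi_2X=0$. So $\widetilde X$ is contractible. ∎

## 7. Dimension spectra

Say that a homomorphism $T\to G$ has property $(*)$ if it induces isomorphisms on homology and cohomology in degrees at least $3$, with coefficients in every $G$-module. This holds when a $K(G,1)$ is obtained from a $K(T,1)$ by attaching cells of dimension at most $2$.

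**Lemma 7.1.** *If an inclusion $T\le G$ has $(*)$, then every $H\le G$ satisfies*
$$\max\{2,\dim H\}=\max\{2,\ \sup_g\dim(H\cap T^g)\}.$$
*In particular, $G$ is torsion-free if $T$ is.*

*Proof.* For $i\ge3$ and an $RH$-module $A$, Shapiro's lemma and Mackey's formula give
$$H^i(H;A)\cong H^i(G;\mathrm{Coind}_H^GA)\cong H^i(T;\mathrm{Coind}_H^GA)\cong\prod_gH^i(H\cap T^g;A),$$
where $g$ runs over double coset representatives. For homology, use induced modules and direct sums. The last assertion holds because nontrivial finite groups have $\mathrm{cd}_{\mathbb Z}=\infty$. ∎

**Proof of Corollary C.** Apply Proposition 3.2 with $B$ a rose on generators of $H$. Let $(r_n)$ list all nonempty cyclically reduced words, and let $J$ index those that are trivial in $H$. The group $M_3\ge H$ is finitely presented with solvable word problem. Now use Proposition 3.2(4), Theorem B and Lemma 7.1. ∎

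For Theorem A we need an effective version of the monsters of [FS]. We use the following special case of [FS, Theorem 3.1].

> Let $\Lambda$ be a torsion-free hyperbolic group, $H\le\Lambda$ a non-cyclic subgroup, and $F\subset\Lambda$ a finite set. One can attach finitely many $2$-cells to a $K(\Lambda,1)$ to obtain a $K(\bar\Lambda,1)$, where $\bar\Lambda$ is torsion-free, non-cyclic and hyperbolic, $F$ injects into $\bar\Lambda$, and $H$ maps onto $\bar\Lambda$.

**Lemma 7.2.** *From a computable sequence $3\le d_0\le d_1\le\cdots$ one can construct, uniformly, a finitely generated torsion-free group $T$ and a solution of its word problem, such that $\dim T=\sup d_i$ and every proper subgroup has dimension at most $2$. If the sequence is constant, a $K(T,1)$ is obtained from a finite aspherical $d_0$-complex by attaching a computable sequence of $2$-cells.*

*Proof.* It is semidecidable whether a finite complex is aspherical with hyperbolic fundamental group. Papasoglu's algorithm [P] halts exactly on presentations of hyperbolic groups and returns a hyperbolicity constant. From this constant one solves the word problem, decides torsion-freeness, and builds a finite classifying space from the Rips complex [BH, III.Γ.2–3]. One then searches for a homotopy equivalence with the given complex, using simplicial approximation.

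A finitely generated subgroup of a torsion-free hyperbolic group is cyclic exactly when its generators commute. So for finitely generated $H$, the $2$-cells in the quoted theorem can be found by search. Likewise we can find a finite aspherical $d$-complex $X_d$ with hyperbolic fundamental group and $H_d(X_d;\mathbb Z)\ne0$. Closed orientable hyperbolic manifolds show that one exists.

Start with $X_{d_0}$, fix generators of its fundamental group, and list all pairs of words in them. Stage $i\ge1$ has two steps.

1. If $d_i>d_{i-1}$, wedge on $X_{d_i}$ and apply the quoted theorem with $H$ the previous fundamental group.
2. If the words of the $i$-th pair do not commute, apply the theorem to the subgroup they generate.

In both steps, require injectivity on the ball of radius $i$ in the fixed generators. Let $T$ be the direct limit.

A word of length at most $i$ is trivial in $T$ exactly when it is trivial at stage $i$. This solves the word problem. Any two elements generate either $T$ or a cyclic group. So proper subgroups are torsion-free and locally cyclic, and have dimension at most $2$. The union of the complexes is a $K(T,1)$ of dimension $\sup d_i$, and $H_{d_i}(T;R)\ne0$ for all $i$ and $R$.

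Infinitely many $2$-cells are attached, since a non-cyclic torsion-free hyperbolic group has proper non-abelian subgroups. ∎

**Proof of Theorem A(1).** For each $d\in S$ with $d\ge3$, let $T_d$ come from the constant sequence $d$. Apply Proposition 3.2 to $Y=K(T_d,1)$, with $B$ a one-vertex model of $X_d$. We obtain a group $L_d\ge T_d$ with solvable word problem and a finite $d$-dimensional classifying space.

Both $\pi_1B\to T_d$ and $\pi_1B\to L_d$ have $(*)$, so $T_d\le L_d$ has $(*)$. By Lemma 7.1, each subgroup of $L_d$ has dimension $d$ or at most $2$.

Let $L$ be the free product of $\mathbb Z^2$ and these $L_d$. By the Kurosh subgroup theorem, $L$ realizes $S$. Theorem B gives a simple group $G\ge L$ with a finite classifying space of dimension $\max S$. By Lemma 7.1, $G$ realizes $S$. ∎

**Proof of Theorem A(2).** Write $S\cap\mathbb N=\{d:\exists k\,\forall j\ \varphi(d,k,j)\}$ with $\varphi$ decidable. For each $d\ge3$ and each $k$, define
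$$d_i=\begin{cases}d&\text{if }\varphi(d,k,j)\text{ holds for all }j\le i,\\ d+i&\text{otherwise.}\end{cases}$$
Apply Lemma 7.2 to all these sequences, and also to $d_i=3+i$. The dimensions of the resulting groups form the set $S\setminus\{0,1,2\}$.

Let $A$ be the free product of these groups and $\mathbb Z^2$. It realizes $S$. It has solvable word problem with respect to a computable list of generators $y_0,y_1,\dots$. Form the amalgam
$$M=\big\langle A*F(s,t),\ F(s',t')\ \big|\ y_is^its^{-i}=(s')^it'(s')^{-i}\quad(i\ge0)\big\rangle .$$
The edge group is free, and membership in it is decidable on both sides. On the left, one sees this by projecting to $F(s,t)$. So $M$ is a torsion-free four-generator group with solvable word problem. By (G3), it realizes $S$.

Embed $M$ in a finitely presented torsion-free simple group $G$ as in the proof of Corollary C. By Proposition 3.2(4) and Lemma 7.1, the dimension of any subgroup of $G$ is at most $3$ or is a supremum of elements of $S$. Since $\{0,1,2,3,\infty\}\subseteq S$ and $M\le G$, the group $G$ realizes $S$. ∎
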